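\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}

\begin{document}
\title{Analytic Diffeomorphisms of $S^1$ and Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} The dilations of a half-line, together with a family of affine maps conjugated by $z\to z^2$, generate a free product. The maps in the second family have branch points off the line, and this allows them to contract a disk which is disjoint from the half-line. We use the contraction to solve the relation of a surface group by means of the implicit function theorem, and we use the free product to show that a generic solution is faithful. It follows that the fundamental group of a closed orientable surface of genus at least two acts faithfully by real analytic diffeomorphisms on a closed interval, and on the circle with a global fixed point. This answers a question of Cerveau and Ghys.
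\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The question addressed in this paper is whether a surface group can act faithfully on the circle, by real analytic diffeomorphisms, while fixing a point. There are two things to do. One has to solve a functional equation, the surface relation, with no help from partitions of unity. One then has to make sure that the solution satisfies no further relations. For both purposes we use linear fractional transformations conjugated by a power map. In this introduction we state the result first, and then describe the two steps.

\subsection{Surface Groups with a Fixed Point}

Let $\Gamma_g$ be the fundamental group of the closed orientable surface $\Sigma_g$ of genus $g\ge2$. The familiar analytic actions of $\Gamma_g$ on $S^1$ factor through $PSL(2,\mathbb R)$ or one of its finite covers. In these groups the stabilizer of a point is solvable, so a faithful action of this kind has no fixed point.

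Two weaker forms of our problem have been solved. Marquis and Souto \cite{MS} found surface groups of $C^\infty$ diffeomorphisms of $[0,1]$, with no global fixed point in $(0,1)$ and only countably many points with nontrivial stabilizer. Cantat, Cerveau, Guirardel and Souto \cite{CCGS} embedded $\Gamma_g$ in the group of \emph{germs} of analytic diffeomorphisms at a point; see \cite{Br} for related embeddings in groups of power series. At the end of \cite{CCGS} it is asked whether $\Gamma_2$ embeds in the group of analytic diffeomorphisms of the circle fixing a point. This is described there as the problem which originally motivated Cerveau and Ghys. To our knowledge it has remained open. (For the general state of knowledge on groups of analytic circle diffeomorphisms, see Section 11 of \cite{Navas}.)

\begin{theorem}\label{main} Let $g\ge 2$.

(a) $\Gamma_g$ embeds in the group of increasing real analytic diffeomorphisms of $[0,1]$. The embedding can be chosen so that there is no global fixed point in $(0,1)$, and all but countably many points have trivial stabilizer.

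(b) $\Gamma_g$ embeds in the group of orientation preserving real analytic diffeomorphisms of $S^1$ which fix a given point.
\end{theorem}

The proof is completed in Section \ref{faithful}. An analytic diffeomorphism is determined by its germ at a point. Part (a) therefore contains both the smooth statement and the statement about germs recalled above. Suspension gives the following.

\begin{corollary}\label{foliation} For $g\ge2$ there is a real analytic foliation of codimension one on $\Sigma_g\times S^1$, transverse to the circles, with a compact leaf diffeomorphic to $\Sigma_g$ whose holonomy representation is injective. All but countably many of its leaves are planes.
\end{corollary}

\subsection{Affine Maps Conjugated by $z\to z^2$}

It is convenient to take $I=[0,\infty]\subset\PP$ as the interval. For $n=1,2$ and $\mu>0$ put
\begin{equation}\label{phin}
\phi_n(\mu;z)=\bigl(\mu(z+1)^n+1-\mu\bigr)^{1/n}-1,\qquad z\in I .
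\end{equation}
In the coordinate $w=z+1$, this is the affine map $w\to\mu w+1-\mu$ conjugated by $w\to w^n$. Each $\phi_n(\mu)$ is an analytic diffeomorphism of $I$, and $\phi_n(\mu)\circ\phi_n(\mu')=\phi_n(\mu\mu')$. Note that $\phi_1(\mu;z)=\mu z$.

\begin{theorem}\label{free} The one parameter groups $\phi_1$ and $\phi_2$ generate their free product.
\end{theorem}

These flows, and the method of proof, are modeled on the work of Dalthorp and Pickrell \cite{DP}. They conjugate $PSU(1,1)$ by $z\to z^n$, and they exclude relations among the resulting groups by computing the degree of a word, viewed as an algebraic function. Theorem \ref{free} is an interval version of their result. It is also close to the theorems of White \cite{White}, Cohen \cite{Cohen} and Panazzolo \cite{Panazzolo}, and we do not claim it as new. We include a short proof by the degree method in Section \ref{radicals}.

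\subsection{Solving the Surface Relation}\label{introrelation}

We use the presentation
\begin{equation}\label{relation}
\Gamma_2=\langle a,b,s,t\ \mid\ ab=(sas^{-1})(tbt^{-1})\rangle .
\end{equation}
(The relation can be rewritten as $(a^{-1}sas^{-1})(tbt^{-1}b^{-1})=1$.) Fix a small $\epsilon>0$, and set
$$\mu=1-\epsilon,\qquad X=\phi_2(\mu),\qquad Z=\phi_1(2).$$
Then $(a,b,s,t)=(\id,\id,X,Z)$ is a trivial solution of the relation. We will perturb it, allowing singularities in the disks
$$D_1=\{|z+2|<\tfrac12\},\qquad D_2=\{|z+1|<\tfrac15\},\qquad D_3=\{|z+1|<\tfrac1{10}\}.$$

\begin{theorem}\label{manifold} Suppose that $\epsilon$ is sufficiently small. Consider the quadruples $(a,b,s,t)$ for which
$$a-\id\in V(D_1\cup D_3),\quad b^{-1}-\id\in V(D_2),\quad sX^{-1}-\id,\ tZ^{-1}-\id\in V(D_3),$$
where $V(D)$ is the Banach space of functions holomorphic off $D$ defined in Subsection \ref{notation}.

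(a) In a suitable neighborhood of $(\id,\id,X,Z)$, the quadruples which satisfy the relation (\ref{relation}) form a connected real analytic Banach manifold $\mathcal M$.

(b) The faithful representations of $\Gamma_2$ form a residual subset of $\mathcal M$.
\end{theorem}

The usual obstacle to a statement like (a) is that composition shrinks the domain of holomorphy. Here the geometry prevents this. The point $-2$ is an attracting fixed point of $X$, and $X$ maps $\overline{D_1}$ into $D_1$. The branch points of $X$ lie in $D_2$, and $Z$ maps $\overline{D_2}$ into $D_1$. Hence the right hand side of (\ref{relation}) is holomorphic on a \emph{larger} domain than the left hand side, and the ordinary implicit function theorem applies.

For (b) we follow the scheme of \cite{BGSS} and \cite{CCGS}, which combines Dehn twists, a lemma of Baumslag \cite{Baumslag}, and Baire's theorem. The new point is that we do not need the twisting curve to lie in a flow.

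\subsection{Further Questions}

Our embeddings are obtained by a category argument, and their linear parts at the endpoints are nontrivial. We do not address the following.

\begin{question} Can the embedding in Theorem \ref{main}(b) be chosen tangent to the identity at the fixed point? Can its generators be algebraic functions?
\end{question}

\begin{question} Does every finitely generated fully residually free group act faithfully on $[0,1]$ by analytic diffeomorphisms?
\end{question}

\subsection{Plan of the Paper}

Section \ref{background} collects elementary facts about $X$ and $Z$ and about polar parts. Theorem \ref{free} is proved in Section \ref{radicals}. In Section \ref{linear} we construct a right inverse for the linearized relation, and in Section \ref{nonlinear} we deduce Theorem \ref{manifold}(a). Section \ref{faithful} contains the proofs of Theorem \ref{manifold}(b), Theorem \ref{main} and Corollary \ref{foliation}. Section \ref{germs} is a brief comparison with the case of germs. The form of Baumslag's lemma that we need is proved in an Appendix.

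\subsection{Basic Notation}\label{notation}

$\Diff^\omega(I)$ is the group of increasing real analytic diffeomorphisms of $I$, with $1/z$ as the coordinate at $\infty$. Products of maps are compositions.

Let $D$ be a union of disks with disjoint closures, chosen among the $D_i$. Then $V(D)$ is the real Banach space of functions $u$ such that $u(z)/z$ is continuous on $\PP\setminus D$ and holomorphic in the interior of this set, and $u(\bar z)=\overline{u(z)}$. The norm is
$$\|u\|=\sup_{\PP\setminus D}|u(z)/z| .$$
If $\|u\|$ is small, then $\id+u$ restricts to an element of $\Diff^\omega(I)$.

We write $\Omega=\PP\setminus(D_1\cup D_2)$, and
$$E=\{e\in V(D_1\cup D_2): e(z)/z \text{ vanishes at } 0 \text{ and at }\infty\},\qquad E_1=E\cap V(D_1).$$

Functions are pushed forward as vector fields: $f_*u=(f'u)\circ f^{-1}$.

The letter $C$, and the symbol $O(\cdot)$, refer to constants independent of $\epsilon$.

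\section{Background}\label{background}

\subsection{From the Interval to the Circle}\label{tocircle}

A linear fractional transformation identifies $I$ with $[0,1]$. If $f\in\Diff^\omega(I)$, then $f(z)/z$ is analytic and positive on $I$, endpoints included. Hence
$$\hat f(\zeta)=\zeta\left(\frac{f(\zeta^2)}{\zeta^2}\right)^{1/2}$$
is an orientation preserving analytic diffeomorphism of the circle $\mathbb R\cup\{\infty\}$, and it fixes $0$ and $\infty$. It is the conjugate of $f$ by $\zeta\to\zeta^2$, so $f\to\hat f$ is an injective homomorphism.

\subsection{The Maps $X$ and $Z$}

The formula
\begin{equation}\label{extension}
\phi_2(\nu;z)=\sqrt{\nu}\,(z+1)\left(1+\frac{1-\nu}{\nu(z+1)^2}\right)^{1/2}-1
\end{equation}
extends $\phi_2(\nu)$ holomorphically to $|z+1|^2>|1-\nu|/\nu$. For every $\delta>0$, $\phi_2(\nu;z)/z\to1$ uniformly on $|z+1|\ge\delta$ as $\nu\to1$. Uniformly on compact subsets of $\C\setminus\{-1\}$,
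\begin{equation}\label{vfield}
X^{\pm1}=\id\pm\epsilon v+O(\epsilon^2),\qquad v(z)=-\frac{z(z+2)}{2(z+1)} .
\end{equation}

\begin{lemma}\label{geometry} For small $\epsilon$ the maps $X^{\pm1}$ are holomorphic on $|z+1|\ge\frac1{20}$, and the following hold.

(a) $X(\overline{D_1})\subset D_1$, and $|(X^n)'|\le3\mu^n$ on $\overline{D_1}$ for all $n\ge0$.

(b) $X^{-1}(\Omega)$ is disjoint from $\overline{D_1}\cup\overline{D_3}$.

(c) $Z(\overline{D_2})\subset D_1$, so that $Z^{-1}(\Omega)$ is disjoint from $\overline{D_2}$.
\end{lemma}

\begin{proof} We have $X(-2)=-2$. By (\ref{vfield}), on $\overline{D_1}$,
$$\frac{X(z)+2}{z+2}=1+\epsilon\left(-\frac12+\frac1{2(z+1)}\right)+O(\epsilon^2).$$
Since $\mathrm{Re}(z+1)<0$ there, this has modulus less than $1$ for small $\epsilon$. Differentiating $(X^n+1)^2=\mu^n(z+1)^2+1-\mu^n$ gives $(X^n)'=\mu^n(z+1)/(X^n+1)$. Both $|z+1|$ and $|X^n+1|$ lie in $[\frac12,\frac32]$, and (a) follows.

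The set $X^{-1}(\Omega)$ misses $\overline{D_3}$ because $X^{-1}$ is close to the identity on $\Omega$. It misses $\overline{D_1}$ by (a), since $X\circ X^{-1}=\id$ on $\Omega$. Finally $Z(D_2)$ is the disk with center $-2$ and radius $\frac25$.
\end{proof}

The operators $X_*$ and $Z_*$ do not change the values of $u(z)/z$ at $0$ and $\infty$. Together with Lemma \ref{geometry}, this shows that
$$1-X_*:V(D_1\cup D_3)\to E,\qquad 1-Z_*:V(D_2)\to E$$
are bounded operators.

\subsection{Polar Parts}

Let $i=1$ or $2$. Suppose that $f$ is holomorphic just outside $\overline{D_i}$ and continuous up to $\partial D_i$. Set
$$P_if(p)=\frac1{2\pi\sqrt{-1}}\oint_{\partial D_i}\frac{f(\zeta)\,d\zeta}{p-\zeta}\quad(p\notin\overline{D_i}),\qquad \pi_if=P_if-P_if(0).$$
Then $P_if$ is holomorphic outside $\overline{D_i}$ and vanishes at $\infty$, and $f-P_if$ extends holomorphically across $\overline{D_i}$.

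An element $e\in E$ is bounded at $\infty$ and vanishes at $0$. By Liouville's theorem
$$e=\pi_1e+\pi_2e .$$
The maps $\pi_i:E\to V(D_i)$ are bounded. Indeed $\pi_1e$ is bounded by $C\|e\|$ near $\partial D_2$, directly from the integral, hence so is $\pi_2e=e-\pi_1e$, and the maximum principle applies. The same holds with the indices exchanged.

\section{Radicals and Degree: Proof of Theorem \ref{free}}\label{radicals}

A reduced word involving only $\phi_1$ is a nontrivial dilation. Any other reduced word is a dilation composed with
$$\phi_2(\mu_k)\phi_1(\lambda_k)\cdots\phi_2(\mu_1)\phi_1(\lambda_1),$$
where $k\ge1$, $\mu_j\ne1$ for all $j$, and $\lambda_j\ne1$ for $j\ge2$. It suffices to show that this composition is not a rational function.

In the coordinate $w_0=z+1$, the partial compositions $w_1,\dots,w_k$ satisfy
\begin{equation}\label{tower}
w_j^2=\mu_jy_j^2+1-\mu_j,\qquad y_j=\lambda_jw_{j-1}+1-\lambda_j .
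\end{equation}
Let $K_j=\C(w_0,\dots,w_j)$, a subfield of the meromorphic germs at $w_0=1$. Theorem \ref{free} is a consequence of the following degree formula, which gives $w_k\notin\C(w_0)$.

\begin{lemma} $[K_j:K_{j-1}]=2$ for $1\le j\le k$.
\end{lemma}

\begin{proof} For a finite set $S\subset\C$ let $p_S(T)=\prod_{r\in S}(T-r)$. Along with the lemma, we prove by induction on $j$:

\smallskip
$(*)_j$: \emph{If $S$ is nonempty and of even cardinality, and if either $j=0$ or $S\ne-S$, then $p_S(w_j)$ is not a square in $K_j$.}
\smallskip

The case $j=0$ is clear. Assume $(*)_{j-1}$. We first claim that
\begin{equation}\label{nonsquare}
p_R(w_j^2)\text{ is not a square in }K_{j-1}\text{ if $R$ has an element other than }1-\mu_j .
\end{equation}
By (\ref{tower}), the factor $w_j^2-r$ with $r=1-\mu_j$, if present, is a square in $K_{j-1}$. Every other factor is a quadratic polynomial in $w_{j-1}$ with two distinct roots, whose mean is $1-1/\lambda_j$. Different factors have no common root. So, modulo squares, $p_R(w_j^2)$ equals $p_{S'}(w_{j-1})$, where $S'$ is nonempty, of even cardinality, and has mean $1-1/\lambda_j$. For $j\ge2$ the mean is nonzero, so $S'\ne-S'$. The claim now follows from $(*)_{j-1}$.

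Taking $R=\{0\}$, and using $\mu_j\ne1$, we obtain $[K_j:K_{j-1}]=2$.

Now let $S$ be as in $(*)_j$. The norm of $p_S(w_j)$ from $K_j$ to $K_{j-1}$ is $\prod_{r\in S}(r^2-w_j^2)$. Modulo squares this is $p_R(w_j^2)$, where $R$ is the set of numbers which are the square of exactly one element of $S$. The set $R$ is nonempty because $S\ne-S$, and it has even cardinality because $S$ does. So $R$ has at least two elements, and by (\ref{nonsquare}) the norm is not a square. Hence $p_S(w_j)$ is not a square in $K_j$.
\end{proof}

\section{The Linearized Relation}\label{linear}

\begin{proposition}\label{rightinverse} For sufficiently small $\epsilon$, the operator
$$L:V(D_1)\times V(D_2)\to E,\qquad L(u,w)=(1-X_*)u-(1-Z_*)w,$$
has a bounded right inverse.
\end{proposition}

The proof has three steps. We use $Z$ to move singularities from $D_2$ into $D_1$. We use the contraction of $X$ to absorb singularities in $D_1$. This leaves an error, due to the branch points of $X$, which is nearly of rank one.

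\subsection{Reduction to One Disk}

Define a bounded operator $\Pi:E\to E_1$ by
$$\Pi e=e-(1-Z_*)\pi_2e=\pi_1e+Z_*\pi_2e .$$
The first expression shows that $\Pi e\in E$. The second shows that $\Pi e$ is holomorphic off $\overline{D_1}$. Let
$$M=\Pi(1-X_*):V(D_1)\to E_1 .$$
It is enough to find a bounded right inverse for $M$. Indeed, given $e\in E$, choose $u$ with $Mu=\Pi e$, and let $e'=e-(1-X_*)u$. Then $\Pi e'=0$, which means $e'=(1-Z_*)\pi_2e'$. Therefore $L(u,-\pi_2e')=e$.

\subsection{Summing over the Contraction}

\begin{lemma}\label{sum} Let $\Delta=\{|z+1|\le\frac25\}$. There is a bounded operator $U:E_1\to V(D_1)$ such that
$$\pi_1(1-X_*)Ue=e,\qquad \sup_\Delta|Ue|\le C\|e\|/\epsilon .$$
\end{lemma}

\begin{proof} For $n\ge0$, $f$ continuous on $\partial D_1$, and $p\notin\overline{D_1}$, set
$$T_nf(p)=\frac1{2\pi\sqrt{-1}}\oint_{\partial D_1}\frac{f(\zeta)\,(X^n)'(\zeta)^2}{p-X^n(\zeta)}\,d\zeta .$$
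These operators annihilate functions which are holomorphic in $D_1$ and continuous on $\overline{D_1}$. We have $T_0=P_1$, and Cauchy's formula gives $T_1T_n=T_{n+1}$.

If $u\in V(D_1)$, then $X_*u$ is holomorphic between the curves $X(\partial D_1)$ and $\partial D_1$, and continuous up to both. Moving the contour to $X(\partial D_1)$ and changing variables, we find
\begin{equation}\label{T1}
P_1X_*u=T_1u .
\end{equation}

For $e\in E_1$ define
$$h=\sum_{n\ge0}T_ne,\qquad Ue=h-h(0).$$
The term $n=0$ is $e-e(\infty)$. For $n\ge1$, $X^n(\overline{D_1})$ lies in the compact subset $X(\overline{D_1})$ of $D_1$. By Lemma \ref{geometry}(a) the series therefore converges geometrically and uniformly on $\PP\setminus D_1$, and $U$ is bounded (with a norm which depends on $\epsilon$). By (\ref{T1}),
$$P_1(1-X_*)Ue=h-T_1h=P_1e .$$
Since $\pi_1e=e$, this is the first assertion.

The set $\Delta\cup\{0\}$ is at distance at least $\frac1{10}$ from $\overline{D_1}$. On this set $|T_ne|\le C\mu^{2n}\|e\|$, with $C$ independent of $\epsilon$ and $n$. Since $\sum\mu^{2n}\le1/\epsilon$, the second assertion follows.
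\end{proof}

\subsection{The Contribution of the Branch Points}

Let $e_0(z)=z^2/(z+2)^2$, an element of $E_1$.

\begin{lemma}\label{branch} (a) There are linear functionals $\ell_1,\ell_2$, with $|\ell_i(f)|\le C\sup_\Delta|f|$, such that for all $f\in V(D_1)$
$$Z_*\pi_2(1-X_*)f=\epsilon\,\ell_1(f)\frac z{z+2}+\epsilon\,\ell_2(f)\,e_0+O\bigl(\epsilon^2\sup\nolimits_\Delta|f|\bigr)$$
in the norm of $V(D_1)$.

(b) For the function $f(z)=z$ we have $Mf=-\epsilon e_0+O(\epsilon^2)$.
\end{lemma}

\begin{proof} The function $f$ is holomorphic on $\Delta$. By (\ref{vfield}) and Cauchy's estimates,
$$(1-X_*)f=\epsilon(vf'-v'f)+O\bigl(\epsilon^2\sup\nolimits_\Delta|f|\bigr)$$
on the annulus $\frac16\le|z+1|\le\frac14$. Computing $P_2$ on the inner circle of this annulus, we see that $\pi_2$ of the error term satisfies the same bound in $V(D_2)$.

The only singularity of $vf'-v'f$ in $\Delta$ is a pole of order at most two at $-1$, with coefficients bounded by $C\sup_\Delta|f|$. Since $Z_*u(z)=2u(z/2)$, the function $Z_*\pi_2(vf'-v'f)$ is rational, is bounded at $\infty$, vanishes at $0$, and has only a pole of order at most two at $-2$. Such functions are spanned by $z/(z+2)$ and $e_0$. This proves (a).

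For $f(z)=z$, the function $(1-X_*)f$ is holomorphic in $D_1$, so $Mf=Z_*\pi_2(1-X_*)f$. A direct calculation gives
$$v-zv'=-\frac{z^2}{2(z+1)^2}.$$
This function is fixed by $\pi_2$, and $Z_*$ sends it to $-e_0$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{rightinverse}] Let $e\in E_1$. By Lemmas \ref{sum} and \ref{branch}(a),
$$MUe=e+\epsilon\,\ell_1(Ue)\frac z{z+2}+\epsilon\,\ell_2(Ue)\,e_0+O(\epsilon\|e\|),$$
and $|\epsilon\,\ell_i(Ue)|\le C\|e\|$. The functions $MUe$, $e$ and $e_0$ belong to $E_1$, so their derivatives vanish at $0$. Hence $\epsilon\,\ell_1(Ue)=O(\epsilon\|e\|)$. Define a bounded operator $R:E_1\to V(D_1)$ by
$$Re(z)=Ue(z)+\ell_2(Ue)\,z .$$
By Lemma \ref{branch}(b), the added term cancels the multiple of $e_0$, up to an error $O(\epsilon^2|\ell_2(Ue)|)=O(\epsilon\|e\|)$. Thus
$$MRe=e+O(\epsilon\|e\|).$$
For small $\epsilon$ the operator $MR$ is invertible on $E_1$, and $R(MR)^{-1}$ is a bounded right inverse of $M$.
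\end{proof}

From now on $\epsilon$ is fixed, small enough for Lemma \ref{geometry} and Proposition \ref{rightinverse}.

\section{The Nonlinear Relation: Proof of Theorem \ref{manifold}(a)}\label{nonlinear}

Let
$$\mathbf B=V(D_1\cup D_3)\times V(D_2)\times V(D_3)\times V(D_3).$$
A small $p=(u,w,\xi,\eta)\in\mathbf B$ determines four elements of $\Diff^\omega(I)$:
\begin{equation}\label{quadruple}
a=\id+u,\qquad b=(\id+w)^{-1},\qquad s=(\id+\xi)X,\qquad t=(\id+\eta)Z .
\end{equation}
The relation (\ref{relation}) is equivalent to the vanishing on $I$ of
\begin{equation}\label{F}
F(p)=a-(sas^{-1})\circ(tbt^{-1})\circ(\id+w).
\end{equation}

\begin{lemma}\label{analytic} $F$ is a real analytic map from a neighborhood of $0$ in $\mathbf B$ to $E$. Moreover $F(0)=0$, and
$$DF(0)(u,w,\xi,\eta)=(1-X_*)u-(1-Z_*)w .$$
\end{lemma}

\begin{proof} Let $p$ vary in the complexification of $\mathbf B$. We use the following consequence of Cauchy's estimates and Rouch\'e's theorem. Suppose that $Q$ is a compact subset of $\PP\setminus\overline D$. For small $f$ in the complexification of $V(D)$, the maps $(\id+f)^{\pm1}$ are holomorphic on a fixed neighborhood of $Q$ and depend holomorphically on $f$. Their ratios to $z$ tend to $1$ uniformly there as $f\to0$.

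In (\ref{F}), the first term $a$ and the innermost map $\id+w$ are defined on all of $\Omega$, including its boundary. The remaining maps are applied in the order
$$(\id+\eta)^{-1},\ Z^{-1},\ b,\ Z,\ \id+\eta,\ (\id+\xi)^{-1},\ X^{-1},\ a,\ X,\ \id+\xi .$$
Follow the set $\Omega$ through this list when $p=0$.
\begin{itemize}
\item The maps $(\id+\eta)^{\pm1}$ and $(\id+\xi)^{\pm1}$ are evaluated on $\Omega$, which misses $\overline{D_3}$.
\item The map $b$ is evaluated on $Z^{-1}(\Omega)$, which misses $\overline{D_2}$.
\item The map $a$ is evaluated on $X^{-1}(\Omega)$, which misses $\overline{D_1}\cup\overline{D_3}$.
\item The maps $X^{-1}$ and $X$ are evaluated on $\Omega$ and $X^{-1}(\Omega)$, which miss $\overline{D_3}$.
\end{itemize}
Here we have used Lemma \ref{geometry}. Thus each of these maps is evaluated on a compact subset of the \emph{open} set on which it is holomorphic.

It follows that for small $p$ the function $F(p)(z)/z$ is continuous on $\Omega$, holomorphic in the interior, and bounded uniformly in $p$. For each $z$ it is holomorphic in $p$. Hence $F$ is holomorphic as a map into the complexification of $V(D_1\cup D_2)$, and it sends real points to real points.

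All the maps involved fix $0$ and $\infty$. By the chain rule, the two terms in (\ref{F}) have the same multiplier at $0$, and also at $\infty$. So $F(p)\in E$.

Finally, $F(0,0,\xi,\eta)=0$. The first variations at $p=0$ of $sas^{-1}$, $tbt^{-1}$ and $\id+w$ are $X_*u$, $-Z_*w$ and $w$, respectively. This gives the formula for $DF(0)$.
\end{proof}

Since $V(D_1)\subset V(D_1\cup D_3)$, Proposition \ref{rightinverse} shows that $DF(0)$ has a bounded right inverse. In particular its kernel is complemented. We apply the analytic implicit function theorem in Banach spaces (see Section 15 of \cite{Deimling}). It provides a neighborhood $\mathcal N$ of $0$ in $\mathbf B$ such that
$$\mathcal M=F^{-1}(0)\cap\mathcal N$$
is the image of an open ball of $\ker DF(0)$ under a real analytic embedding.

The interior of $\Omega$ is connected and contains $I$. So $F(p)=0$ if and only if the quadruple (\ref{quadruple}) satisfies (\ref{relation}) in $\Diff^\omega(I)$. This proves Theorem \ref{manifold}(a).

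For $p\in\mathcal M$ we write $\rho_p:\Gamma_2\to\Diff^\omega(I)$ for the corresponding representation. We take $\mathcal N$ small enough that $\|\eta\|<\frac12$ on it.

\section{Faithfulness: Proof of Theorem \ref{main}}\label{faithful}

\subsection{Explicit Solutions}

Let $\mathbb F$ be the free group on $a,b$. For $n\ge0$ define $f_n:\Gamma_2\to\mathbb F$ by
\begin{equation}\label{fn}
f_n(a)=a,\quad f_n(b)=b,\quad f_n(s)=(ab)^na^n,\quad f_n(t)=(ab)^nb^n .
\end{equation}
By Lemma \ref{baumslag} of the Appendix, if $\gamma\ne1$ then $f_n(\gamma)\ne1$ for all large $n$.

The homomorphisms $f_n$ have continuous analogues. For $n\ge0$ and $\theta=(\alpha,\beta,\sigma,\tau)\in(0,\infty)^4$, set
\begin{equation}\label{explicit}
a=\phi_2(\alpha),\quad b=\phi_1(\beta),\quad s=(ab)^n\phi_2(\sigma),\quad t=(ab)^n\phi_1(\tau).
\end{equation}
Since $\phi_2(\sigma)$ commutes with $a$, and $\phi_1(\tau)$ commutes with $b$,
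$$(sas^{-1})(tbt^{-1})=(ab)^n\,ab\,(ab)^{-n}=ab .$$
So (\ref{explicit}) defines a representation $\rho_{n,\theta}:\Gamma_2\to\Diff^\omega(I)$.

\begin{lemma}\label{inM} Fix $n$. For all $\theta$ in a neighborhood of $\theta_0=(1,1,\mu,2)$, there is $p\in\mathcal M$ with $\rho_{n,\theta}=\rho_p$.
\end{lemma}

\begin{proof} The quadruple (\ref{explicit}) has the form (\ref{quadruple}), with
$$\id+u=\phi_2(\alpha),\qquad \id+w=\phi_1(1/\beta),$$
$$\id+\xi=(ab)^n\phi_2(\sigma/\mu),\qquad \id+\eta=(ab)^n\phi_1(\tau/2).$$
Here $w$ is linear. Each of the other three maps is a composition of at most $2n+1$ maps $\phi_i(\nu)$, with $\nu\to1$ as $\theta\to\theta_0$. By (\ref{extension}), when $\theta$ is near $\theta_0$ these compositions are holomorphic on a neighborhood of $\PP\setminus D_3$, and $p=(u,w,\xi,\eta)\to0$ in $\mathbf B$ as $\theta\to\theta_0$. Thus $p\in\mathcal N$ for $\theta$ near $\theta_0$. The relation holds, so $p\in\mathcal M$.
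\end{proof}

\subsection{Proof of Theorem \ref{manifold}(b)}

Fix $\gamma\in\Gamma_2$, $\gamma\ne1$. We claim that $\rho_p(\gamma)\ne\id$ for some $p\in\mathcal M$.

Suppose not. By Lemma \ref{inM}, for every $n$ we have $\rho_{n,\theta}(\gamma)=\id$ for $\theta$ near $\theta_0$. For $z\in(0,\infty)$ the function $\theta\to\rho_{n,\theta}(\gamma)(z)$ is real analytic on all of $(0,\infty)^4$. Therefore $\rho_{n,\theta}(\gamma)=\id$ for all $n$ and all $\theta$. Take $\theta=(2,2,2^n,2^n)$. Comparing (\ref{fn}) and (\ref{explicit}), we get
$$\rho_{n,\theta}=\iota\circ f_n,\qquad\text{where }\ \iota(a)=\phi_2(2),\quad\iota(b)=\phi_1(2).$$
By Theorem \ref{free}, $\iota$ is injective on $\mathbb F$. So $f_n(\gamma)=1$ for all $n$, which contradicts Lemma \ref{baumslag}. This proves the claim.

Consequently there is $z\in(0,\infty)$ for which the function $p\to\rho_p(\gamma)(z)-z$ does not vanish identically on $\mathcal M$. This function is real analytic, and $\mathcal M$ is analytically parameterized by a ball in a Banach space. Its zero set is therefore closed and nowhere dense. Since $\Gamma_2$ is countable, the set of $p$ for which $\rho_p$ is injective is residual in $\mathcal M$. By Baire's theorem it is not empty. \qed

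\subsection{Proof of Theorem \ref{main} and Corollary \ref{foliation}}

Choose $p\in\mathcal M$ with $\rho_p$ injective. For $g\ge2$, $\Sigma_g$ is a finite cover of $\Sigma_2$, so $\Gamma_g$ is a subgroup of finite index in $\Gamma_2$. Restrict $\rho_p$ to this subgroup.

Since $\|\eta\|<\frac12$, we have $\rho_p(t)(z)>z$ on $(0,\infty)$. Some positive power of $t$ lies in $\Gamma_g$, so $\Gamma_g$ has no global fixed point in $(0,\infty)$. A nontrivial analytic diffeomorphism of $I$ has finitely many fixed points, so only countably many points have nontrivial stabilizer. This proves (a). Part (b) follows from (a) and Subsection \ref{tocircle}.

For the corollary, suspend the action in (b). The result is an oriented circle bundle over $\Sigma_g$, with an analytic foliation transverse to the fibers. The fixed point gives a compact leaf which is a section, so the bundle is trivial. The holonomy of this leaf is the representation by germs at the fixed point, which is injective by analytic continuation. The leaf through a point with trivial stabilizer is the universal cover of $\Sigma_g$. \qed

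\section{Comparison with Germs}\label{germs}

For germs, the surface relation can be solved using Koenigs' theorem. A germ with multiplier in $(0,1)$ is linearizable, so it lies in a flow, and two such germs with the same multiplier are conjugate. This is the starting point of \cite{CCGS}. On a closed interval the linearizations at the two endpoints need not match. Their discrepancy is a functional invariant, the Mather invariant, and it obstructs both conclusions.

In our construction the global problem is moved off the interval, to the disks $D_1$ and $D_2$. The role of Koenigs' theorem is played by the series in Lemma \ref{sum}, which is a sum over the orbit of a contraction at the point $-2$.

\begin{remark} (a) Linear fractional transformations alone would not do. An increasing linear fractional transformation of $I$ is a hyperbolic isometry of $\PP\setminus I$, so it cannot map a closed disk in this domain into its own interior. Conjugation by $w\to w^2$ doubles the fixed point $w=1$, producing the sink $w=-1$. The price is a pair of branch points, whose effect is computed in Lemma \ref{branch}. The same branch points are responsible for the degree formula of Section \ref{radicals}.

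(b) In (\ref{explicit}) the element $ab$ is not assumed to lie in a flow, and only its integer powers are used. These powers are available, for every $n$, because $ab$ is the identity at the base point of $\mathcal M$.
\end{remark}

\section{Appendix: Twisted Folding Maps}

The following is a standard variant of a lemma of Baumslag \cite{Baumslag}; compare \cite{BGSS} and \cite{CCGS}. Geometrically, $\Sigma_2$ is the double of a pair of pants. The map $f_n$ in (\ref{fn}) is the folding map, composed with powers of the Dehn twists about the three boundary curves.

\begin{lemma}\label{baumslag} If $\gamma\in\Gamma_2$ and $\gamma\ne1$, then $f_n(\gamma)\ne1$ for all sufficiently large $n$.
\end{lemma}

\begin{proof} Put $g_0=ab$, $g_1=a$ and $g_2=b$. Consider the graph of groups with two vertices, each carrying a copy of $\mathbb F$, and three edges $e_0,e_1,e_2$ from the first vertex to the second. The edge $e_i$ identifies the two copies of $\langle g_i\rangle$. Its fundamental group at the first vertex has the presentation (\ref{relation}), with $s=e_0e_1^{-1}$ and $t=e_0e_2^{-1}$. The homomorphism $f_n$ is obtained by mapping both vertex groups identically to $\mathbb F$, and
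$$e_0\to g_0^n,\qquad e_1\to g_1^{-n},\qquad e_2\to g_2^{-n}.$$

Write $\gamma=h_0e_{i_1}h_1e_{i_2}^{-1}h_2\cdots e_{i_m}^{-1}h_m$, with the $h_j$ in the vertex groups and $m$ minimal. If $m=0$, then $f_n(\gamma)=h_0\ne1$. Otherwise
$$f_n(\gamma)=h_0G_1^nh_1G_2^n\cdots G_m^nh_m,\qquad G_j=g_{i_j}^{\pm1}.$$
By minimality, $h_j\notin\langle g_{i_j}\rangle$ whenever $i_j=i_{j+1}$.

We claim that $G_j$ and $h_jG_{j+1}h_j^{-1}$ do not commute. Neither is a proper power. If they commuted, they would be equal or mutually inverse. Passing to the abelianization would then give $i_j=i_{j+1}$, and show that $h_j$ commutes with $g_{i_j}$. This would force $h_j\in\langle g_{i_j}\rangle$, a contradiction.

Each $G_j$ acts on the boundary $\partial\mathbb F$ with an attracting fixed point $G_j^+$ and a repelling fixed point $G_j^-$, and $G_j^n\to G_j^+$ locally uniformly away from $G_j^-$. Noncommuting elements of $\mathbb F$ have no common fixed point in $\partial\mathbb F$. By the claim, $h_jG_{j+1}^+\ne G_j^-$ for $1\le j<m$. Choose $x\in\partial\mathbb F$ with $h_mx\ne G_m^-$ and $x\ne h_0G_1^+$. Applying the factors one at a time, from right to left, we see that $f_n(\gamma)x\to h_0G_1^+$ as $n\to\infty$. Hence $f_n(\gamma)x\ne x$ for large $n$.
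\end{proof}

\end{document}
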